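\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Generic connecting orbits for families of Tonelli Hamiltonians in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\sic}{\sigma^\infty_c}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}

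\begin{document}
\maketitle

\begin{abstract}
Mandorino attached to a family of Tonelli Hamiltonians and to a cohomology class $c$ a subspace $R(c)$ of directions in which diffusion is possible. We enlarge this subspace, remove the equi-semiconcavity assumption from his theorem, and study the generic case on any closed manifold. For a generic pair of Hamiltonians, $R(c)$ is the whole cohomology for every $c$, so that all classes force each other. This extends to all dimensions the generic drift theorems of Moeckel and Le Calvez. For a generic single Hamiltonian, a class with $R(c)\neq\{0\}$ forces a full neighborhood of itself. Mather's escape conjecture for the standard flat torus follows. The main tool is that, for a dense set of potentials, the weak KAM solutions form a set of locally finite box dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

By the work of Birkhoff and Mather \cite{Mat91}, the orbits of an exact twist map of the cylinder can cross any region free of essential invariant circles. KAM theory shows that these circles cannot always be perturbed away. Things are different for a \emph{polysystem}, in which several maps may be iterated in any order. Moeckel \cite{Moe02} and Le Calvez \cite{LeC07} showed that only the circles common to all the maps prevent drift, and that a generic pair has none.

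\medbreak
In higher dimension, Mather \cite{Mat93} gave variational conditions for the existence of connecting orbits. Bernard \cite{Ber08} expressed them through a forcing relation between cohomology classes, and Mandorino \cite{Man11} extended this to polysystems. His main theorem provides a subspace $R(c)$ of directions in which a class $c$ can be moved. He computed $R(c)$ on the cylinder. In higher dimension he described it by obstructions whose size was left undetermined.

\medbreak
In this paper we show that these obstructions vanish for a generic pair, for all classes at once. The difficulty is that there are uncountably many classes. Cheng and Yan \cite{CY04,CY09} met the same difficulty along normally hyperbolic cylinders (see also \cite{BKZ16}). They used the order of the invariant circles to show that the relevant barrier functions form a set of finite dimension. We keep their idea of counting dimensions. Since no order is available, we obtain the dimension bound from a quantitative version of the theorem of Bernard and Contreras \cite{BC08} on the generic finiteness of the number of ergodic minimizing measures.

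\subsection{Main results}

Let $M$ be a closed connected manifold of dimension $d$, and let $b=\dim H^1(M,\R)$. A Tonelli Hamiltonian is a $C^2$ function on $T^*M\times\T$ which is superlinear in $p$, satisfies $\partial_p^2H>0$, and has a complete flow. A \emph{polyorbit} of a family $\F$ of such Hamiltonians is a sequence in which each point is the image of the previous one by the time-one map of some member of $\F$.

The mutual forcing relation $\dashv\vdash_\F$ is an equivalence relation on $H^1(M,\R)$, recalled in Section \ref{notation}. Its dynamical meaning is given by \cite[Proposition 2]{Man11}. Within one equivalence class, polyorbits join the graphs of any two closed forms, connect any two Aubry sets of members of $\F$, and visit arbitrary neighborhoods of any sequence of Mather sets.

The main theorem of \cite{Man11} is the following statement with $R(c)$ in place of $R^+(c)$, under the assumption that $\F$ is equi-semiconcave (for instance finite). Both subspaces are defined in Section \ref{mechanism}.

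\begin{theorem}\label{general}
Let $\F$ be any non-empty family of Tonelli Hamiltonians and let $c\in H^1(M,\R)$. There are a neighborhood $U$ of $c$, $\eps>0$ and $N\in\N$ such that
\[
c'\ \dashv\vdash_{N,\F}\ c'+e\qquad\text{for all } c'\in U \text{ and all } e\in R^+(c) \text{ with } |e|<\eps .
\]
If $\F$ is equi-semiconcave, then $R^+(c)\supseteq R(c)$.
\end{theorem}

Our main results compute these subspaces. Call $H$ \emph{tame} if $H-V$ is Tonelli for every $V\in C^2(M\times\T)$. Only completeness is at stake here. It holds if $|\partial_tH|\le \mathrm{const}\,(1+|H|)$, hence for autonomous Hamiltonians. We fix $2\le r\le\infty$, and \emph{generic} means belonging to a residual set. Potentials $V$ are taken in $C^r(M\times\T)$.

\begin{theorem}\label{pairs}
Let $H_0,H_1$ be Tonelli Hamiltonians, with $H_0$ tame. Let $\F$ be one of the following pairs:
\begin{itemize}
\item[(i)] $\{H_0-V_0,\ H_1-V_1\}$, where $H_1$ is tame and $(V_0,V_1)$ is generic;
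\item[(ii)] $\{H_0(x,p+dW_x,t)-V,\ H_1\}$, where $(V,W)\in C^r(M\times\T)\times C^\infty(M)$ is generic.
\end{itemize}
Then $R(c)=H^1(M,\R)$ for every $c$. Consequently, for any family containing $\F$, all cohomology classes force each other.
\end{theorem}

In (ii), one of the two Hamiltonians is arbitrary and is not perturbed.

For a single Hamiltonian, a class whose projected Aubry set $\A(c)$ is all of $M$ carries an invariant graph and forces no other class. KAM tori show that this can happen robustly. On the other hand, as soon as Mandorino's theorem gives one direction, generically all directions are allowed.

\begin{theorem}\label{single}
Let $H$ be tame. For generic $V$, the family $\{H-V\}$ has the following property. If the preimage of $\A(c)$ in some connected finite cover of $M$ is disconnected, then $R^+(c)=H^1(M,\R)$, and $c$ is interior to its forcing class. This applies whenever a closed non-exact one-form vanishes near $\A(c)$, and in particular whenever $R(c)\ne\{0\}$.
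\end{theorem}

Both theorems rest on the next one and on its proof.

\begin{theorem}\label{dimension}
Let $H$ be tame and $r<\infty$. For a dense set of $V\in C^r(M\times\T)$ and every compact $C\subset H^1(M,\R)$, the set
\[
\{(c,u):\ c\in C,\ u \text{ is a $c$-weak KAM solution of } H-V,\ \min u=0\}
\]
has finite upper box dimension for the uniform distance. The bound depends only on $d$, $b$ and $r$.
\end{theorem}

We give two applications of Theorem \ref{single}.

\begin{corollary}\label{unstable}
On $T^*(\T^m\times\T^n)$, $m,n\ge1$, let $H=G(I)+\frac12|y|^2-U(x)$. Assume that $G$ is Tonelli and that $U\in C^2(\T^n)$ has a unique minimum point. Let $C\subset\R^m$ be compact and connected. There is $\eps>0$ such that, for generic $V$ with $\|V\|_\infty<\eps$, all the classes in $C\times\{0\}$ force each other for $H-V$.
\end{corollary}

\begin{corollary}\label{escape}
Let $d\ge2$. For generic $V\in C^r(\T^d\times\T)$, the Hamiltonian $\frac12|p|^2-V(x,t)$ has an orbit with $|p(t)|\to\infty$ as $t\to+\infty$.
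\end{corollary}

Let us compare these statements with other work. Generic transitivity of pairs is known for area-preserving maps of surfaces \cite{KN}, and for Hamiltonian flows with arbitrary switching times \cite{Man13} (negative times being allowed in the non-compact case). In higher dimension, blenders give transitive iterated function systems and laminations for perturbations of suitable product systems \cite{NP,Par26}. Theorem \ref{pairs} uses only forward time-one maps and assumes no structure.

The closest results to Theorem \ref{single} are Bernard's Arnold mechanism \cite[Section 9]{Ber08}, which assumes a non-degeneracy of minimal heteroclinic orbits, and its generic verification along families of invariant circles \cite{CY04,CY09,BKZ16}; see \cite{CX23} for nearly integrable systems. Diffusion with several rotators is known for small smooth perturbations of systems with a hyperbolic equilibrium \cite{DT18,CL21}. Corollary \ref{unstable} needs no hyperbolicity, and only uniform smallness. Corollary \ref{escape} is the case of the standard flat torus in Mather's conjecture \cite[Section 13]{Mat93}. The theorems of \cite{BT99,DLS00} on this problem need a hyperbolic closed orbit of the unperturbed flow, and \cite{Du26} treats twist maps with the $C^{1,\alpha}$ topology on potentials.

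\medbreak
Some questions remain open. We do not know whether $\A(c)\ne M$ suffices in Theorem \ref{single} when $d>1$, or whether $W$ can be omitted in Theorem \ref{pairs}(ii). Unlike some of the works above, we obtain neither analytic genericity nor diffusion times.

\subsection{Structure of the paper}

Section \ref{notation} collects notation and known facts. Section \ref{mechanism} defines $R^+(c)$ and proves Theorem \ref{general}. Theorems \ref{dimension} and \ref{pairs} are proved in Sections \ref{sec:dimension} and \ref{sec:pairs}. Section \ref{sec:single} contains the proofs of Theorem \ref{single} and of its corollaries.

\section{Notation. Forcing, costs and weak KAM theory}\label{notation}

We fix a Riemannian metric on $M$ and a norm on $H^1(M,\R)$. We also choose a smooth closed form in each class, linearly in the class, and denote both by the same letter. For compact $I\subseteq M$, let $I^\bot$ be the space of smooth closed one-forms vanishing near $I$, and $[I^\bot]$ its image in cohomology.

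Semiconcavity always means semiconcavity with linear modulus. We use two elementary facts. If a sum of semiconcave functions has a local minimum at a point, each term is differentiable there. If a semiconcave function is touched from below at a point by a function differentiable there, it is differentiable there with the same differential.

\subsection{The forcing relation and costs}

For a closed form $\eta$ and a semiconcave $u$, the pseudograph $\G_{\eta,u}$ is the set of the points $(x,\eta_x+du_x)$ where $du_x$ exists. Its class is $[\eta]$. We write $\G\vdash_{N,\F}\G'$ if each point of $\G'$ is reached from $\G$ by a polyorbit of at most $N$ steps. We write $c\vdash_{N,\F}c'$ if for each $\G$ of class $c$ this holds for some $\G'$ of class $c'$. The symbol $\dashv\vdash$ means that the relation holds both ways. When $N$ is omitted, it holds for some $N$.

A \emph{cost} is a continuous function $B$ on $M\times M$. We set
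\[
T_Bu(y)=\min_x\,\{u(x)+B(x,y)\},\qquad B'\circ B(x,y)=\min_z\,\{B(x,z)+B'(z,y)\}.
\]
If $L$ is the Lagrangian of a member of $\F$, then $A_{L,\eta}(x,y)$ is the minimum of $\int_0^1(L-\eta)$ over the curves from $x$ to $y$. Let $\sigma$ be the set of families $(B_\eta)_\eta$ obtained from the $A_L$ by finitely many compositions, minima and additions of constants. Let $\sic$ be the uniform closure of $\{B_c:B\in\sigma\}$.

By \cite[Section 4]{Man11}, for $B\in\sigma$ the cost $B_\eta$ is semiconcave and depends continuously on $\eta$. Moreover, there is $N$ depending only on $B$ such that
\begin{equation}\label{flow}
\bigl(x,\eta_x-\partial_1B_\eta(x,y)\bigr)\ \vdash_{N,\F}\ \bigl(y,\eta_y+\partial_2B_\eta(x,y)\bigr)
\end{equation}
whenever the two derivatives exist. The polyorbit follows a curve realizing $B_\eta(x,y)$, so each of its steps is a minimizer for some $A_{L,\eta}$.

\subsection{Weak KAM theory on coverings}\label{wkam}

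By a \emph{covering} we mean a pair $(\xi,p)$, where $\xi\colon\hat M\to M$ is a connected finite cover and $p\ge1$ is an integer. Its degree is $q=p\deg\xi$. There are countably many coverings up to isomorphism. When none is mentioned, we use $(\mathrm{id},1)$.

Fix a Tonelli Lagrangian $L$, a class $c$ and a covering. The infimum of the mean action of $L-c$ over closed curves of integer period is the same in $M$ and in $\hat M$. It is denoted by $-\alpha(c)$. The \emph{normalized cost} $A$ is the time-one action of $L-c+\alpha(c)$ on $\hat M$, and $A^n$ is its $n$-fold composition.

A continuous $u$ is a \emph{solution} if $u=T_{A^p}u$, and a \emph{subsolution} if $u\le T_{A^p}u$. A continuous $v$ is a \emph{cosolution} if $v=\min_y\{A^p(\cdot,y)+v(y)\}$. They are \emph{normalized} if their minimum is $0$. For the trivial covering, the solutions are the weak KAM solutions. The following facts are standard; see \cite{Ber08,Zav23}, and \cite{CP02} for covers.

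\begin{itemize}
\item[(K1)] The barrier $h=\liminf_n A^{pn}$ is a uniform limit of finite minima of the $A^{pn}$, and satisfies the triangle inequality. The functions $h(x,\cdot)$, and $T_hu$ for continuous $u$, are solutions. The functions $h(\cdot,y)$ are cosolutions. Subsolutions satisfy $u(y)-u(x)\le h(x,y)$.
\item[(K2)] The Aubry set $\A=\{x:h(x,x)=0\}$ is compact and non-empty. It is the preimage under $\xi$ of the Aubry set $\A(c)\subseteq M$, whatever $p$ is. The relation $h(x,y)+h(y,x)=0$ divides it into compact \emph{static classes}, on each of which the difference of two subsolutions is constant. Every solution satisfies $u=\min_\zeta\{u(\zeta)+h(\zeta,\cdot)\}$, where $\zeta$ runs over one point of each class.
\item[(K3)] Every solution $u$ is differentiable on $\A$. There is a homeomorphism $\varphi$ of $\A$ such that, for $x\in\A$, the orbit of $(x,c_x+du_x)$ under the time-one map projects to the $\varphi$-orbit of $x$. The static classes are invariant under $\varphi^p$. For $x\in\A$, the equality $u(y)=u(x)+A^p(x,y)$ holds exactly when $y=\varphi^p(x)$, and it is realized by the $\varphi$-orbit.
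\end{itemize}

If $H$ is tame with Lagrangian $L$, then $H-V$ has Lagrangian $L+V$. We write $A_{c,V}$ for its normalized cost, which is continuous in $(c,V)$ for the uniform norms.

\begin{itemize}
\item[(K4)] Fix a covering, a compact set $C$ of classes and a $C^2$-compact set of potentials. There is $\Lambda\ge1$ such that, for $c\in C$ and $V$ in a $C^2$-neighborhood of that set, time-one minimizers have speed at most $\Lambda$, and $A_{c,V}(x,y)$ is $\Lambda$-Lipschitz in each of $x$, $y$ and $c$.
\end{itemize}
Indeed, minimizers have bounded action, so they meet a fixed compact subset of the tangent bundle. Completeness and continuous dependence of the flow then bound their speeds and momenta. It follows that solutions and cosolutions are $\Lambda$-Lipschitz. Thus, when $(c,V)$ converges, normalized solutions and cosolutions subconverge to those of the limit. We refer to this as \emph{compactness of solutions}.

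\medbreak
A \emph{configuration} is a sequence $(x_i)$ in $\hat M$ indexed by an interval of $\Z$. Its cost is $\sum A(x_i,x_{i+1})$. A \emph{loop} is a periodic configuration with a specified period, which is a multiple of $p$; its cost is taken over one period. Two configurations are \emph{$\delta$-apart} if $\dist(x_i,x'_j)\ge\delta$ whenever $i\equiv j \pmod p$.

Given a solution $u$, extend $u_i=T_A^iu$ to a $p$-periodic sequence. The \emph{defect} of a configuration is the sum of the non-negative numbers
\[
A(x_i,x_{i+1})+u_i(x_i)-u_{i+1}(x_{i+1}).
\]
The configuration is \emph{calibrated} if its defect is $0$. Every point is the end of a calibrated configuration $(x_i)_{i\le0}$. The cost of a loop equals its defect over one period. Moving one end of a step by a distance $s$ changes its defect by at most $2\Lambda s$. Hence:
\begin{itemize}
\item[(K5)] If a configuration has defect at most $e$, and $\dist(x_i,x_j)\le s$ with $i<j$ and $i\equiv j\pmod p$, then $x_i,\dots,x_{j-1}$ extends to a loop of cost at most $e+2\Lambda s$.
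\end{itemize}
Reversing time gives the same notions for cosolutions.

\section{The Mather mechanism with windows}\label{mechanism}

We add constraints to the minimization problems of \cite{Man11}. Constraints which are not saturated are a classical device \cite{Mat91}, also behind \cite[Section 9]{Ber08}. The use of finite covers goes back to Fathi \cite{Fat98}.

\begin{definition}
A \emph{chain} is a string $\omega=(D_0,B_0,\dots,D_n,B_n)$ of non-empty compact sets $D_i\subseteq M$, called \emph{windows}, and of costs $B_i\in\sic$. For $u\in C(M)$, set
\begin{equation}\label{chain}
T_\omega u(x_{n+1})=\min_{x_0\in D_0,\dots,x_n\in D_n}\Bigl\{u(x_0)+\sum_{i=0}^nB_i(x_i,x_{i+1})\Bigr\}.
\end{equation}
Let $I_i$ be the compact set of the coordinates $x_i$ of all minimizers, for all $x_{n+1}\in M$. The chain is \emph{admissible} for $u$ if $I_i\subseteq\inte D_i$ for every $i$. We put
\[
R(u,\omega)=\sum_i[I_i^\bot],\qquad R^w(c)=\bigcap_{u\in C(M)}\ \bigcup_{\omega\text{ admissible for }u}R(u,\omega).
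\]
For a connected finite cover $\xi$, let $R_\xi(c)$ be the set of classes $e$ such that $\xi^*e$ belongs to the set $R^w(\xi^*c)$ of the lifted family. Finally, $R^+(c)=\sum_\xi R_\xi(c)$.
\end{definition}

For equi-semiconcave $\F$, the space $R(c)$ of \cite[Section 5.2]{Man11} is given by the formula for $R^w(c)$, with $u$ semiconcave and all windows equal to $M$.

\begin{lemma}\label{concat}
If $\omega$ is admissible for $u$ and $\omega'$ is admissible for $T_\omega u$, then their concatenation is admissible for $u$, and
\[
R(u,\omega\omega')\supseteq R(u,\omega)+R(T_\omega u,\omega').
\]
The set $R^w(c)$ is a vector subspace, and every $u$ has an admissible chain with $R(u,\omega)\supseteq R^w(c)$. If $\F$ is equi-semiconcave, then $R^w(c)\supseteq R(c)$.
\end{lemma}

\begin{proof}
The two parts of a minimizer for $\omega\omega'$ are minimizers for $(u,\omega)$ and for $(T_\omega u,\omega')$. This proves the first claim. Choose $e_1,\dots,e_m\in R^w(c)$ spanning the linear hull of $R^w(c)$. Starting from any $u$, concatenate $m$ chains which provide $e_1,\dots,e_m$ in turn. The resulting subspace $R(u,\omega)$ contains the hull, which proves the second claim. For the last one, start with the chain $(M,A_{L,c})$, which makes $u$ semiconcave.
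\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
\emph{Step 1. Forcing near one function.} Fix $u\in C(M)$ and a chain as in Lemma \ref{concat}. Choose linear maps $\nu_i\colon R^w(c)\to I_i^\bot$ with $\sum_i[\nu_i(e)]=e$. There are open sets $U_i$, with $I_i\subseteq U_i\subseteq D_i$, on which all the forms $\nu_i(e)$ vanish. By compactness there is $\rho>0$ such that all minimizers in \eqref{chain} remain in $\prod U_i$ when $u$ and the $B_i$ are changed by less than $\rho$.

Choose $\tilde B_i\in\sigma$ with $\|\tilde B_{i,c}-B_i\|_\infty<\rho$. Put $\eta_{-1}=c'$, $\eta_i=\eta_{i-1}+\nu_i(e)$ and $B_i'=\tilde B_{i,\eta_i}$. For $c'$ near $c$ and $e$ small, we have $\|B_i'-B_i\|_\infty<\rho$. Let $u'$ be semiconcave with $\|u'-u\|_\infty<\rho$. Let $w$ be given by \eqref{chain} with the data $u'$ and $B'_i$. It is semiconcave.

Let $x_{n+1}$ be a point of differentiability of $w$, and take a corresponding minimizer. Since it is interior, the following derivatives exist and satisfy
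\begin{gather*}
du'_{x_0}=-\partial_1B'_0(x_0,x_1),\qquad dw_{x_{n+1}}=\partial_2B'_n(x_n,x_{n+1}),\\
\partial_2B'_{i-1}(x_{i-1},x_i)=-\partial_1B'_i(x_i,x_{i+1})\qquad(1\le i\le n).
\end{gather*}
The forms $\eta_{i-1}$ and $\eta_i$ agree at $x_i$, so the polyorbits given by \eqref{flow} fit together. Thus $\G_{c',u'}\vdash_{N,\F}\G_{\eta_n,w}$, where $[\eta_n]=c'+e$ and $N$ depends only on the $\tilde B_i$.

\medbreak
\emph{Step 2. Uniformity.} Fix one Lagrangian $L$ of the family. Modulo constants, the image of $T_{A_{L,c}}$ is relatively compact. Cover its closure by finitely many balls $B(u_j,\rho_j/2)$, with $\rho_j$ given by Step 1. Let $c'$ be near $c$ and let $u$ be any semiconcave function. Up to a constant, $u'=T_{A_{L,c'}}u$ lies in some $B(u_j,\rho_j)$, and $\G_{c',u}\vdash_{1,\F}\G_{c',u'}$. Hence $c'\vdash_{N,\F}c'+e$, with a fixed $N$, for all $c'$ near $c$ and all small $e\in R^w(c)$.

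\medbreak
\emph{Step 3. Covers and sums.} Apply Step 2 on $\hat M$. For small $e\in R_\xi(c)$, the lift of $\G_{c',u}$ forces some $\G_{\xi^*(c'+e),w}$. The function $\bar w(x)=\min_{\xi(y)=x}w(y)$ is semiconcave, and $\G_{c'+e,\bar w}$ is contained in the projection of that pseudograph. So the conclusion of Step 2 holds for $R_\xi(c)$.

The space $R^+(c)$ is the sum of finitely many $R_\xi(c)$, and a small vector in it is a sum of small vectors of these. Since the conclusion is uniform in $c'$, it passes to $R^+(c)$ by transitivity. Applying it to $c'+e$ and $-e$ gives the reverse relation.
\end{proof}

\begin{remark}
The proof uses finitely many elements of $\sigma$, each up to a uniform error. Its conclusion therefore persists, with the same subspace, when uniformly small potentials are added, provided the flows remain complete. In Theorem \ref{pairs}(i), the mutual forcing of all the classes in a given ball thus holds on an open and dense set of pairs of potentials.
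\end{remark}

\section{The dimension of the set of weak KAM solutions}\label{sec:dimension}

\subsection{Outline of Section \ref{sec:dimension}}

We show that, for a random potential and every class, only a bounded number of very cheap loops can stay apart from each other. A long calibrated configuration contains a cheap loop, so it comes close to one of these. A solution is therefore almost determined by boundedly many of its values and by a finite-time action. All the bounds are polynomial in the precision $\delta$.

From now on, $K$ denotes positive constants independent of $\delta$. In this section $H$ is tame.

\subsection{An isolation lemma}

The next lemma is a variant, with several parameters, of the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV87}.

Let $X$ be a set, let $\ell\colon X\to\R$ be bounded below, and let $m\colon X\to\R^N$ be bounded. For $a\in\R^N$, put $F_a=\ell+a\cdot m$. An \emph{$\eps$-minimizer} is an element $\gamma$ with $F_a(\gamma)<\inf F_a+\eps$.

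\begin{lemma}\label{isolation}
Let $q,s\ge1$ be integers, $k=2q(s+1)$ and $\eps,\rho,\lambda>0$. Call $a$ \emph{degenerate} if there are $\eps$-minimizers $\gamma_1,\dots,\gamma_k$ and indices $j_1,\dots,j_k$ such that the matrix $(m_{j_i}(\gamma_l))_{i,l}$ has at most $qk$ non-zero entries, and all its diagonal entries are at least $\rho$. The degenerate set is open, and its probability for the uniform law on $[0,\lambda]^N$ is at most
\[
\Bigl(\frac{2N\eps}{\rho\lambda}\Bigr)^s .
\]
\end{lemma}

\begin{proof}
The set is open because $\inf F_a$ is continuous in $a$. Let $a$ be degenerate. Join $i\neq l$ by an edge if one of the entries $(i,l)$, $(l,i)$ is non-zero. This graph has at most $(q-1)k$ edges. By Tur\'an's theorem, it has an independent set of at least $k/(2q-1)\ge s+1$ vertices. After relabeling, we have $\eps$-minimizers $\gamma_0,\dots,\gamma_s$ and distinct indices $j_1,\dots,j_s$ with
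\begin{equation}\label{diagonal}
m_{j_i}(\gamma_i)\ge\rho,\qquad m_{j_i}(\gamma_l)=0\qquad(1\le i\le s,\ 0\le l\le s,\ l\ne i).
\end{equation}
There are at most $N^s$ choices of these indices. Fix them, and fix all the other coordinates of $a$. Suppose that $a$ and $a'$ both satisfy \eqref{diagonal}, with elements $\gamma_l$ and $\gamma'_l$. Adding the inequalities
\[
F_a(\gamma_i)<F_a(\gamma'_0)+\eps,\qquad F_{a'}(\gamma'_0)<F_{a'}(\gamma_i)+\eps
\]
gives $(a_{j_i}-a'_{j_i})\,m_{j_i}(\gamma_i)<2\eps$. By symmetry, $|a_{j_i}-a'_{j_i}|<2\eps/\rho$. So these parameters lie in one $s$-dimensional cube of side $2\eps/\rho$, and Fubini's theorem gives the bound.
\end{proof}

\subsection{Regular potentials}

For a covering of degree $q$ and for $r<\infty$, set
\[
k=2q(b+2),\qquad \kappa=(b+1)(3d+r+2)+2 .
\]

\begin{definition}
A potential $V\in C^r$ is \emph{regular} if, for every covering and every compact $C\subset H^1(M,\R)$, there is $\delta_1>0$ such that
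\begin{equation}\label{regular}
\begin{gathered}
\text{for $c\in C$ and $\delta<\delta_1$, there are no $k$ pairwise $\delta$-apart loops}\\
\text{whose costs for $A_{c,V}$ are all at most $\delta^\kappa$.}
\end{gathered}
\end{equation}
\end{definition}

\begin{proposition}\label{dense}
For $r<\infty$, regular potentials are dense in $C^r(M\times\T)$.
\end{proposition}

\begin{proof}
For each small dyadic $\delta$, choose a $\delta$-net $y_1,\dots,y_N$ of $M$ with $N\le K\delta^{-d}$. Choose smooth functions $\psi_j^\delta\colon M\times\T\to[0,1]$ which equal $1$ on $B(y_j,2\delta)\times[-\delta,\delta]$, are supported in $B(y_j,3\delta)\times[-2\delta,2\delta]$, and have $C^r$ norm at most $K\delta^{-r}$. Given $V_*\in C^r$, let
\[
V=V_*+\sum_{\delta\le\delta_0}\sum_j a_j^\delta\psi_j^\delta ,
\]
where the $a^\delta_j$ are independent and uniform in $[0,\delta^{r+d+1}]$. These potentials form a compact subset of $C^r$, within $K\delta_0$ of $V_*$. We show that $V$ is almost surely regular. It is enough to treat one covering and one ball $C$. Let $\Lambda$ be given by (K4).

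Fix a dyadic $\delta$ and all the coefficients of the other scales, and put $\eps=\delta^{\kappa-1}$. Let $X$ be the set of closed curves in $\hat M$ of integer period and speed at most $\Lambda$. For $c'$ in an $\eps$-net of $C$, the mean action of $L+V-c'$ on $X$ has the form $\ell+a\cdot m$. Here $a=(a_j^\delta)_j$, and $m_j(\gamma)$ is the mean of $\psi_j^\delta(\xi\gamma(t),t)$.

Suppose that some $c\in C$ has $k$ loops of cost at most $\eps$ which are pairwise $11\Lambda\delta$-apart. Interpolate them by time-one minimizers, to obtain $\gamma_1,\dots,\gamma_k\in X$. For the class $c$, their mean actions are at most $-\alpha(c)+\eps$, while all mean actions are at least $-\alpha(c)$. So they are $K\eps$-minimizers for the nearest $c'$.

For each $l$, choose $j_l$ such that a proportion at least $1/N$ of the points of the $l$-th loop project within $\delta$ of $y_{j_l}$. Then
\[
m_{j_l}(\gamma_l)\ge\rho:=\delta/(\Lambda N).
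\]
If $m_j(\gamma_l)\ne0$, then at some integer time $i$ the point $\gamma_l(i)$ is within $5\Lambda\delta$ of a preimage of $y_j$. Two of our loops cannot share both this preimage and the residue of $i$ modulo $p$. Hence each $m_j$ is non-zero on at most $q$ of the curves, and $a$ is degenerate in the sense of Lemma \ref{isolation}, with $s=b+1$.

The event that $a$ is degenerate for some $c'$ of the net is open in the space of all coefficients. Its probability is at most
\[
K\eps^{-b}\Bigl(\frac{N^2\eps}{\delta^{r+d+2}}\Bigr)^{b+1}\le K\eps\,\delta^{-(b+1)(3d+r+2)}=K\delta .
\]
By the Borel--Cantelli lemma, almost surely it occurs for only finitely many dyadic $\delta$. Given any small $\delta'$, take a dyadic $\delta$ with $11\Lambda\delta\le\delta'<22\Lambda\delta$. Then $(\delta')^\kappa\le\delta^{\kappa-1}$, and \eqref{regular} follows.
\end{proof}

We shall prove genericity as follows. Let $\B$ be a relatively closed subset of an open set of $C^2(M\times\T)$. If $\B$ has empty interior in $C^r$ for each finite $r$, then it is nowhere dense in $C^r$ for each $r\le\infty$. Indeed, smooth functions are dense in $C^r$, and the $C^\infty$ topology is generated by the $C^r$ norms.

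\begin{corollary}\label{finite}
For generic $V$, every covering and every class, $\A$ does not contain $k$ disjoint non-empty compact sets which are forward invariant under $\varphi^p$. In particular, there are finitely many static classes.
\end{corollary}

\begin{proof}
Fix a covering, a closed ball $C$ and an integer $n$. Let $\B$ be the set of potentials for which some solution, for some $c\in C$, has $k$ calibrated configurations $(x_i)_{i\ge0}$ which are pairwise $1/n$-apart. It is closed, by compactness of solutions. By (K5), each such configuration contains loops of arbitrarily small cost, so $\B$ contains no regular potential. Thus $\B$ is nowhere dense. By (K3), $k$ sets as in the statement provide such configurations for some $n$.
\end{proof}

\subsection{Approximation of solutions}

\begin{proposition}\label{approx}
Fix a covering, a compact set $C$, and constants $\Lambda,\delta_1$. Put $D=b(d\kappa+1)+k(d+1)+1$. For each small $\delta$ there are an integer $n_\delta$ and a set $\Theta$ of at most $\delta^{-D}$ data
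\[
\theta=(c',z_1,\dots,z_k,\mu_1,\dots,\mu_k)\in C\times\hat M^k\times\R^k
\]
with the following property. Let $V$ satisfy \eqref{regular} and the bounds in (K4). For every $c\in C$ and every normalized solution $u$, there is $\theta\in\Theta$ with
\[
|c-c'|\le\delta/n_\delta,\qquad |u(z_i)-\mu_i|\le\delta,\qquad\|u-u_\theta\|_\infty\le K\delta,
\]
where
\[
u_\theta=\min_{i\le k,\ 1\le l\le n_\delta}\bigl\{\mu_i+A_{c',V}^{lp}(z_i,\cdot)\bigr\}.
\]
The class $c'$ depends only on $c$, and $K$ does not depend on $V$. The same holds for cosolutions, with $v_\theta=\min\{A_{c',V}^{lp}(\cdot,z_i)+\mu_i\}$.
\end{proposition}

\begin{proof}
Choose $n\le K\delta^{-d\kappa}$ such that, among any $n$ points of $\hat M$, two are within $\delta^\kappa/2\Lambda$. Put $n_\delta=2n$. Consider the loops of cost at most $\delta^\kappa$ and period at most $np$, and take a maximal family of them which are pairwise $\delta$-apart. By \eqref{regular}, it has fewer than $k$ members. List their points of index $0$ as $z_1,\dots,z_k$, with repetitions. We claim that
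\begin{equation}\label{rank}
u\ \le\ \min_{i\le k,\ 1\le l\le 2n}\bigl\{u(z_i)+A_{c,V}^{lp}(z_i,\cdot)\bigr\}\ \le\ u+\delta^\kappa+2\Lambda\delta .
\end{equation}
The first inequality holds for any subsolution.

For the second, take a calibrated configuration $(x_i)_{i\le0}$ ending at a given point. Apply (K5) to two close points among $x_{-p},\dots,x_{-np}$. We get a loop of the kind considered above. By maximality, it is not $\delta$-apart from some member $(y_i)$ of the family. So $\dist(y_m,x_{-j})<\delta$, where $0\le m<np$, $1\le j\le np$, and $p$ divides $m+j$. The configuration
\[
y_0,\dots,y_m,\ x_{-j+1},\dots,x_0
\]
has $m+j$ steps and defect at most $\delta^\kappa+2\Lambda\delta$. Since $y_0$ is one of the $z_i$, this proves \eqref{rank}.

Now move the $z_i$ to a fixed $\delta$-net of $\hat M$, round the values of $u$ there to multiples of $\delta$, and move $c$ to a fixed $(\delta/n_\delta)$-net of $C$. By (K4), the middle term of \eqref{rank} changes by at most $K\delta$. The number of possible data is at most $K(n_\delta/\delta)^b\delta^{-k(d+1)}\le\delta^{-D}$. For cosolutions, reverse time.
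\end{proof}

Theorem \ref{dimension} follows from Propositions \ref{dense} and \ref{approx}, applied to the trivial covering.

\section{Generic pairs of Hamiltonians}\label{sec:pairs}

\subsection{Boxes and test potentials}\label{boxes}

By a \emph{continuum} we mean a compact connected set with more than one point. We use three facts from dimension theory \cite[Chapter II]{HW41}. A compact metric space containing no continuum is zero-dimensional (or empty). So is a countable union of such compact subsets of $M$. In a zero-dimensional set, two disjoint closed subsets can be separated by a clopen partition.

A compact zero-dimensional set $I\subset M$ splits into finitely many disjoint compact pieces, each contained in a small ball. Every closed form is thus exact near $I$, and $[I^\bot]=H^1(M,\R)$.

Fix a finite atlas of $M$, stable under permutations of the coordinates. A \emph{box} is a closed rectangle with rational vertices in one of its charts. Its \emph{slices} are the level sets of the first coordinate. A set \emph{crosses} the box if it meets every slice. This property passes to Hausdorff limits.

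If a continuum meets an open set $O$, it crosses a box contained in $O$. Indeed, it contains arbitrarily small continua through any of its points, and one coordinate maps such a continuum onto a non-trivial interval.

Given a box $Q\subset O$ and numbers $N$ and $\Lambda$, choose distinct slices $Q_1,\dots,Q_N$. Choose smooth functions $\beta_j\ge0$, equal to $1$ near $Q_j$, with disjoint compact supports in $O$. The \emph{test potentials} are $\psi_j(x,t)=\chi(t)\beta_j(x)$, where $\chi\ge0$ is smooth, has integral $1$ and is supported in $(0,\tau)\subset\T$. For small $\tau$, the following holds for every curve $\gamma\colon[0,1]\to M$ of speed at most $\Lambda$:
\begin{itemize}
\item[(T)] The vector $\bigl(\int_0^1\psi_j(\gamma(t),t)\,dt\bigr)_j$ has at most one non-zero entry. It vanishes if $\gamma(0)\notin O$, and it is the $j$-th basis vector if $\gamma(0)\in Q_j$.
\end{itemize}

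\subsection{Proof of Theorem \ref{pairs}}

Consider a pair of Hamiltonians and a class $c$. Let $u$ and $v$ be a solution and a cosolution of the first Hamiltonian, and let $A_1$ be the time-one action of the second. Let $P(u,v)$ be the set of the first coordinates of the minimizers of
\[
u(x)+A_1(x,y)+v(y).
\]

\begin{lemma}\label{criterion}
Suppose that the first Hamiltonian has finitely many static classes at $c$, and that no set $P(u,v)$ contains a continuum. Then $R(c)=H^1(M,\R)$.
\end{lemma}

\begin{proof}
Let $h$ be the barrier of the first Hamiltonian, and choose a point $\zeta_i$ in each static class. Apply the chain $(M,h,M,h\circ A_1)$ to any function $u'$. By (K1), $u=T_hu'$ is a solution. By (K2), $h(y,z)=\min_i\{h(y,\zeta_i)+h(\zeta_i,z)\}$. Therefore the set $I_1$ of this chain is contained in $\bigcup_iP(u,h(\cdot,\zeta_i))$, which is compact and zero-dimensional.
\end{proof}

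The first hypothesis is generic by Corollary \ref{finite}. We verify the second in each case. The last assertion of the theorem then follows from Theorem \ref{general} and the connectedness of $H^1(M,\R)$.

\begin{proof}[Proof of (i)]
Fix a closed ball $C$ and a box $Q$. Let $\B$ be the set of $(V_0,V_1)$ such that some $P(u,v)$, for some $c\in C$, crosses $Q$. It is closed, by compactness of solutions. It suffices to show that it has empty interior for finite $r$.

Let $V_0$ be regular. By Proposition \ref{approx}, there is $D'$ such that the normalized triples $(c,u,v)$ with $c\in C$ have a $\delta$-net of at most $\delta^{-D'}$ elements, for all small $\delta$. Take an integer $s>D'$ and $N=2(s+1)$ test potentials. Consider $V_1+\sum a_j\psi_j$ for $a\in[0,\lambda]^N$, with $\lambda$ small enough for (K4) to apply.

Let $X$ be the set of curves on $[0,1]$ of speed at most $\Lambda$. To each element $(c',u',v')$ of the net we attach
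\[
\ell(\gamma)=u'(\gamma(0))+\int_0^1(L_1+V_1-c')+v'(\gamma(1)),\qquad m_j(\gamma)=\int_0^1\psi_j .
\]
Suppose that the perturbed pair belongs to $\B$. Then, for some triple, a minimizing curve starts on each slice $Q_j$. These $N$ curves are $K\delta$-minimizers for the nearest element of the net. By (T), their matrix is the identity. By Lemma \ref{isolation} with $q=1$, such parameters $a$ have probability at most $K\delta^{s-D'}$. Letting $\delta\to0$ shows that they form a null set. Since regular potentials are dense, $\B$ has empty interior.
\end{proof}

\begin{proof}[Proof of (ii)]
The shift by $dW$ adds $W(x)-W(y)$ to the cost of $H_0-V$. It preserves the static classes, and turns solutions $u$ and cosolutions $v$ into $u-W$ and $v+W$. So we must study the minimizers of
\begin{equation}\label{shifted}
B(x,y)-W(x)+W(y),\qquad\text{where}\quad B(x,y)=u(x)+A_1(x,y)+v(y),
\end{equation}
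and where $u,v$ now belong to $H_0-V$. The set of their first coordinates is the union of compact sets $P_0,P_1,\dots$, where $P_0$ comes from the minimizers with $x=y$, and $P_n$ from those with $\dist(x,y)\ge1/n$. It is enough to exclude continua in each $P_n$.

Fix $C$, $n$ and a box $Q$. If $n\ge1$, we may assume that $Q$ lies in an open set $O$ of diameter less than $1/n$. The set of $(V,W)$ for which some $P_n$, with $c\in C$, crosses $Q$ is closed. We fix a regular $V$ and show that the corresponding set of $W$ has empty interior. The functions $B$ coming from normalized triples with $c\in C$ are equi-semiconcave. As above, they have $\delta$-nets of at most $\delta^{-D'}$ elements.

\emph{The case $n\ge1$.} Replace $W$ by $W-\sum a_j\beta_j$. Argue as in (i), with $X=M\times M$ and $m_j(x,y)=\beta_j(x)-\beta_j(y)$. If $x\in Q_j$ and $\dist(x,y)\ge1/n$, then $y\notin O$. So the matrix is again the identity.

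\emph{The case $n=0$.} In the chart of $Q$, put
\[
W_a(x)=W(x)+\sum_{j=1}^N\beta_j(x)\langle a_j,x\rangle,\qquad a_j\in[0,1]^d .
\]
If $P_0$ crosses $Q$, there are a function $B$ and points $x_j\in Q_j$ such that each $z_j=(x_j,x_j)$ minimizes \eqref{shifted} for $W_a$. Then $B$ is touched from below at $z_j$ by a function of bounded $C^2$ norm. Together with semiconcavity, this gives
\[
|B(z)-B(z_j)-dB_{z_j}(z-z_j)|\le K|z-z_j|^2,\qquad a_j=\partial_1B(z_j)-dW_{x_j}.
\]
Let $a'$, $B'$, $x'_j$ be other such data, with $\|B-B'\|_\infty\le2\delta$ and $|x_j-x'_j|\le\sqrt\delta$. The affine approximations of $B$ at $z_j$ and of $B'$ at $z_j'$ differ by at most $K\delta$ on a ball of radius $\sqrt\delta$. Their slopes therefore differ by at most $K\sqrt\delta$, and $|a_j-a'_j|\le K\sqrt\delta$.

Each slice is covered by $K\delta^{-(d-1)/2}$ sets of diameter $\sqrt\delta$. So the parameters in question have measure at most
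\[
K\delta^{-D'}\,\delta^{-N(d-1)/2}\,\delta^{Nd/2}=K\delta^{N/2-D'}.
\]
For $N>2D'$, they form a null set.
\end{proof}

\section{A generic single Hamiltonian}\label{sec:single}

\subsection{Outline of Section \ref{sec:single}}

With one Hamiltonian, the test potentials also change the solutions. We control this by placing them outside the Aubry set, in a region which almost calibrated configurations visit a bounded number of times. This shows that constrained minimizers generically form zero-dimensional sets outside $\A$. We then construct admissible chains which pass through such sets, first when there are several static classes and then when there is only one.

\subsection{Minimizers outside the Aubry set}

The first lemma is a form of Bernard's semicontinuity theorem for Aubry sets \cite{Ber10}. The strict subsolution in its proof is built as in \cite{Zav12}. The covering is trivial here.

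\begin{lemma}\label{wandering}
Let $A$ be a normalized cost with finitely many static classes, and let $x\notin\A$. There is $\eps_0>0$ with the following property. If $A'$ is the normalized cost of any Tonelli Lagrangian at any class, and $\|A'-A\|_\infty<\eps_0$, then every loop meeting $B(x,\eps_0)$ has $A'$-cost at least $\eps_0$. In particular, the Aubry set of $A'$ misses this ball.
\end{lemma}

\begin{proof}
Let $\Phi=\inf_{n\ge1}A^n$. It is Lipschitz, each $\Phi(z,\cdot)$ is a subsolution, and $\Phi(z,z)>0$ for $z\notin\A$. For a dense sequence $(z_j)_{j\ge1}$, put
\[
f=\sum_j2^{-j}\Phi(z_j,\cdot),\qquad \Delta(y)=\min_{y'}\,\{A(y,y')+f(y)-f(y')\}.
\]
The function $\Delta$ is continuous and non-negative. It is positive outside $\A$, because $\Delta(y)\ge2^{-j}\bigl(\Phi(z_j,z_j)-2\Lambda\dist(y,z_j)\bigr)$.

If the lemma fails, there are costs $A_n\to A$, and loops through points $x_n\to x$ whose $A_n$-costs tend to $0$. After extraction, normalized solutions of the $A_n$ converge to a solution $u$ of $A$. The defect of each step is at most the cost of the loop. So, with $g=u-f$, each step $(y,y')$ of the $n$-th loop satisfies
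\[
g(y')-g(y)\ge\Delta(y)-\eps_n,\qquad\text{where }\eps_n\to0 .
\]
By (K2), $g(\A)$ is finite. Choose $g(x)<s<s'<g(x)+\Delta(x)$ with $[s,s']$ disjoint from $g(\A)$. For large $n$, we have $\eps_n<s'-s$, and $\eps_n<\Delta$ on $g^{-1}[s,s']$. Then no step of the loop leaves $\{g\ge s\}$. But the step starting at $x_n$ enters this set from outside, a contradiction.
\end{proof}

For each cover, let $\mathcal D$ be the countable family of non-empty finite unions of closed balls of $\hat M$ with rational radii and centers in a fixed countable dense set. Given a covering, windows $\mathbf D=(D_0,\dots,D_n)\in\mathcal D^{n+1}$ with $n\ge0$, a solution $u$ and a cosolution $v$, minimize
\begin{equation}\label{constrained}
u(x_0)+\sum_{i=0}^{n-1}A^p(x_i,x_{i+1})+v(x_n),\qquad x_i\in D_i .
\end{equation}
Let $P(u,\mathbf D,v)$ be the set of the coordinates $x_0$ of the minimizers.

\begin{proposition}\label{disconnected}
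Let $H$ be tame. For generic $V$, every covering and every class, no set $P(u,\mathbf D,v)\setminus\A$ contains a continuum.
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction.} Fix a covering, windows $\mathbf D$, a closed ball $C$, an open set $O\subset M$, a box $Q\subset O$ and $\eps_0>0$. Let $\Oo$ be the $C^2$-interior of the set of potentials for which, for all $c\in C$, every loop of $M$ meeting $O$ costs at least $\eps_0$. Let $\B$ be the set of $V\in\Oo$ such that $\xi(P(u,\mathbf D,v))$ crosses $Q$, for some $c\in C$ and some $u,v$. It is closed in $\Oo$.

Let $C$, $O$ and $\eps_0$ range over rational balls, a countable basis and the positive rationals. Suppose that $V$ satisfies Corollary \ref{finite} and that some $P(u,\mathbf D,v)\setminus\A$ contains a continuum. Its projection is a continuum disjoint from $\A(c)$. By Lemma \ref{wandering} and Section \ref{boxes}, $V$ belongs to one of the countably many sets $\B$. So it suffices to show that a regular $V\in\Oo$ is not interior to $\B$ in $C^r$.

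\medbreak
\emph{Step 2. The number of visits.} Take $\Lambda$ as in (K4), for both $M$ and $\hat M$, on a neighborhood of $V$ contained in $\Oo$. There is $J$ such that, among any $J$ points of a configuration, two have congruent indices modulo $p$ and are within $\eps_0/8\Lambda$. For potentials in this neighborhood, a configuration of defect at most $\eps_0/2$ has fewer than $J$ points above $O$. Otherwise (K5) would give a loop of cost at most $3\eps_0/4$, whose projection meets $O$ and costs no more.

\medbreak
\emph{Step 3. The perturbation.} Let $D$ be given by Proposition \ref{approx}. Put $q'=2J+np$, take an integer $s>2D$, and take $N=2q'(s+1)$ test potentials for $Q\subset O$. Let $V_a=V+\sum a_j\psi_j$ for $a\in[0,\lambda]^N$, with $\lambda$ so small that $V_a$ stays in the neighborhood of Step 2.

For $c\in C$, the number $\alpha(c)$ does not depend on $a$. Indeed, $V_a\ge V$. On the other hand, $V$ has loops of arbitrarily small cost; these avoid $O$, so by (T) the curves interpolating them keep their action. It follows that $A_{c,V_a}\ge A_{c,V}$. Hence $V_a$ satisfies \eqref{regular} with the same constants as $V$, and Proposition \ref{approx} applies to all the $V_a$ with one set $\Theta$.

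\medbreak
\emph{Step 4. Counting.} Take two data $\theta=(c',z_i,\mu_i)$ and $\theta'=(c',z'_i,\mu'_i)$ in $\Theta$. Let $X$ consist of the choices of $i,i'\le k$, of $1\le l,l'\le n_\delta$, and of a curve $\gamma\colon[-lp,(n+l')p]\to\hat M$ from $z_i$ to $z'_{i'}$. We require that $\gamma$ have speed at most $\Lambda$, and that $\gamma(jp)\in D_j$ for $0\le j\le n$. Put
\[
\ell(\gamma)=\mu_i+\mu'_{i'}+\int\bigl(L+V-c'+\alpha(c')\bigr),\qquad m_j(\gamma)=\int\psi_j(\xi\gamma(t),t)\,dt .
\]
These objects do not depend on $a$. The infimum of $\ell+a\cdot m$ is the minimum of \eqref{constrained} for the cost $A_{c',V_a}$ and the functions $u_\theta$, $v_{\theta'}$ associated to $V_a$.

Suppose that $V_a\in\B$, with witnesses $c,u,v$, which we normalize. Take the corresponding data $\theta,\theta'$. For each $j\le N$, choose a minimizer $(x_0,\dots,x_n)$ of \eqref{constrained} with $\xi(x_0)\in Q_j$. Join its points by minimizing curves for $(c',V_a)$. Extend the result backward by a curve realizing $u_\theta(x_0)$, and forward by a curve realizing $v_{\theta'}(x_n)$. This gives a $K\delta$-minimizer $\gamma_j\in X$.

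The backward part has cost $u_\theta(x_0)-\mu_i$ for the class $c'$. By the three estimates of Proposition \ref{approx}, its defect for $c$ and $u$ is at most $K\delta$. The same holds for the forward part and $v$. For small $\delta$, Step 2 and (T) show that $m(\gamma_j)$ has at most $q'$ non-zero entries, and that $m_j(\gamma_j)\ge1$.

Thus $a$ is degenerate in the sense of Lemma \ref{isolation}, for one of at most $\delta^{-2D}$ pairs $(\theta,\theta')$. The probability that $V_a\in\B$ is at most $K\delta^{s-2D}$ for every small $\delta$, so it is zero.
\end{proof}

In the next two subsections, $V$ satisfies the conclusions of Corollary \ref{finite} and Proposition \ref{disconnected}, and $\F=\{H-V\}$.

\subsection{Several static classes}

The following argument adapts the Arnold mechanism of \cite[Section 9]{Ber08} to chains.

\begin{proposition}\label{several}
If $c$ has at least two static classes for a covering $(\xi,p)$, then $R_\xi(c)=H^1(M,\R)$.
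\end{proposition}

\begin{proof}
We work on $\hat M$. By (K1), the barrier $h$ may be used in chains, and the chain $(\hat M,h)$ turns any function into a solution. By Lemma \ref{concat}, it suffices to find, for each solution $u$, an admissible chain with one window contained in a small ball.

Let $S_i$ be the static classes, choose $\zeta_i\in S_i$, and put $E_i=h(\zeta_i,\cdot)$ and
\[
\Nn_{ij}=\{x: h(\zeta_i,x)+h(x,\zeta_j)=h(\zeta_i,\zeta_j)\},\qquad\Nn=\bigcup_{i,j}\Nn_{ij}.
\]
By Proposition \ref{disconnected} with $\mathbf D=(\hat M)$, the set $\Nn\setminus\A$ is zero-dimensional.

\medbreak
\emph{Step 1. Let $S$ be a static class or a point of $\Nn\setminus\A$. Then $S$ has arbitrarily small compact neighborhoods whose boundaries miss $\Nn$.} We call these neighborhoods \emph{clean}.

For small $s$, the compact set $\Nn\cap\{s\le\dist(\cdot,S)\le2s\}$ is zero-dimensional. Split it into two disjoint compact sets, containing its points at distance $s$ and at distance $2s$ respectively. The union of the first one with $\Nn\cap\{\dist(\cdot,S)\le s\}$ is clopen in $\Nn$. A thin closed neighborhood of this union is clean.

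\medbreak
\emph{Step 2. Sources.} Call $i$ a \emph{source} of a solution $w$ if $w(\zeta_i)<w(\zeta_l)+h(\zeta_l,\zeta_i)$ for all $l\ne i$. Every solution has a source, since a cycle of equalities would identify two distinct classes. If $i$ is a source, then (K2) gives $w=w(\zeta_i)+E_i$ near $S_i$.

Let $D$ be a small clean neighborhood of $S_i$. The chain $(D,h)$ turns $w$ into $w(\zeta_i)+E_i$. A minimizer $x$ for the endpoint $y$ satisfies $h(\zeta_i,x)+h(x,y)=h(\zeta_i,y)$. Choose $l$ with $h(x,y)=h(x,\zeta_l)+h(\zeta_l,y)$. The triangle inequality gives $x\in\Nn_{il}$. Hence $x\notin\partial D$, and $(D,h)$ is admissible for $w$.

\medbreak
\emph{Step 3. A heteroclinic window.} Let $i$ be a source of $u$. The relation $\zeta_l\in\Nn_{ij}$ between $l$ and $j$ is a partial order. Choose $j\ne i$ minimal among the indices different from $i$. Then $\Nn_{ij}\cap\A=S_i\cup S_j$.

We claim that $\Nn_{ij}\not\subseteq\A$. Take configurations from $\zeta_i$ to $\zeta_j$, of lengths divisible by $p$, whose costs tend to $h(\zeta_i,\zeta_j)$. Their defects for $E_i$ tend to $0$, and their points of index divisible by $p$ accumulate only on $\Nn_{ij}$. If $\Nn_{ij}=S_i\cup S_j$, we get in the limit $x\in S_i$ and $y\in S_j$ with $E_i(y)=E_i(x)+A^p(x,y)$. This contradicts (K3).

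Let $D'$ be a clean neighborhood of a point of $\Nn_{ij}\setminus\A$, contained in a small ball disjoint from $\A$. Consider the solution
\[
w(y)=\min_{x\in D'}\,\{E_i(x)+h(x,y)\}.
\]
It satisfies $w(\zeta_j)=h(\zeta_i,\zeta_j)$. For $y\in S_j$ we have $h(\cdot,y)=h(\cdot,\zeta_j)+h(\zeta_j,y)$, so the minimizers lie in $\Nn_{ij}\cap D'\subset\inte D'$. By compactness, they remain interior for $y$ near $S_j$.

The index $j$ is a source of $w$. Otherwise there would be $l\ne j$ and $x\in D'$ with
\[
h(\zeta_i,x)+h(x,\zeta_l)+h(\zeta_l,\zeta_j)=h(\zeta_i,\zeta_j).
\]
This gives $\zeta_l\in\Nn_{ij}$, hence $l=i$, hence $x\in S_i$, which is impossible.

\medbreak
\emph{Step 4. Conclusion.} Let $D$ and $D''$ be small clean neighborhoods of $S_i$ and $S_j$. Apply the chain $(D,h,D',h,D'',h)$ to $u$, and take a minimizer $(x_0,x_1,x_2)$. The point $x_2$ is interior by Step 2 applied to $w$. The point $x_1$ is interior by Step 3, since $x_2\in D''$. The point $x_0$ is interior by Step 2 applied to $u$. So the chain is admissible, and $D'$ is the required window.
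\end{proof}

\subsection{One static class}

\begin{proposition}\label{one}
Let $\xi$ be a cover in which $\A$ is disconnected. Suppose that $c$ has one static class for $(\xi,p)$, for every $p$. Then $R_\xi(c)=H^1(M,\R)$.
\end{proposition}

\begin{proof}
We use the covering $(\xi,1)$. Fix $\zeta\in\A$, and put $u=h(\zeta,\cdot)$ and $v=h(\cdot,\zeta)$. Then $h(x,y)=v(x)+u(y)$. The function $u+v$ is non-negative and vanishes exactly on $\A$. Choose disjoint sets $D^0,D^1\in\mathcal D$, both meeting $\A$, whose interiors cover $\A$. Let $\eps_0>0$ be the minimum of $u+v$ outside these interiors.

Define the \emph{excess} of a configuration $(x_0,\dots,x_n)$ as the value of \eqref{constrained}. It equals the defect plus $(u+v)(x_n)$, and it does not increase when the first or the last point is deleted. So a configuration of excess less than $\eps_0$ stays in $\inte D^0\cup\inte D^1$. By (K3), those of excess $0$ are exactly the segments of $\varphi$-orbits. For a word $w=w_0\dots w_n$ in the letters $0,1$, let $e(w)$ be the least excess of a configuration with itinerary $w$, that is, with $x_i\in D^{w_i}$.

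\medbreak
\emph{Step 1. It suffices to find a word with $0<e(w)<\eps_0$.} Apply the chain $(D^{w_0},A,D^{w_1},\dots,A,D^{w_n},h)$ to $u$. Its minimizers realize $e(w)$, whatever the endpoint is, so it is admissible. As in Step 1 of the proof of Theorem \ref{general}, each minimizer is the projection of the orbit of $(x_0,c_{x_0}+du_{x_0})$. If $x_0$ were in $\A$, the excess would be $0$ by (K3). So the compact set $I_0$ misses $\A$, and it is zero-dimensional by Proposition \ref{disconnected}. Since $(\hat M,h)$ turns every function into $u$ plus a constant, Lemma \ref{concat} gives the conclusion.

We now assume that no such word exists, and derive a contradiction. Choose $n_0$ such that, among any $n_0$ points, two are within $\eps_0/4\Lambda$. Put $\eps_1=\eps_0/n_0$. We consider loops starting at $\zeta$, and record their itineraries over one period.

\medbreak
\emph{Step 2. If such a loop has cost less than $\eps_1$ and itinerary $w$, then $w^\infty$ is the itinerary of a forward $\varphi$-orbit.} Going $n_0$ times around the loop shows that $e(w^{n_0})<\eps_0$, so $e(w^{n_0})=0$.

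Suppose that $e(w^n)=0$ with $n\ge n_0$, and take a configuration realizing it. Two of its $n$ blocks start within $\eps_0/4\Lambda$ of each other. Close the part between them by (K5), and insert the resulting loop at its first point. We get a configuration of excess at most $\eps_0/2$ with itinerary $w^{n'}$, where $n'>n$. So $e(w^{n+1})<\eps_0$, and hence $e(w^{n+1})=0$. The claim follows by induction and compactness.

\medbreak
\emph{Step 3. Only finitely many sequences $w^\infty$ arise in Step 2.} The itinerary depends continuously on the point of $\A$. So the closures of the orbits found in Step 2 are disjoint, unless their itineraries are shifts of each other. Corollary \ref{finite} gives the claim. Let $n_1$ be a common period of these sequences.

\medbreak
\emph{Step 4. The contradiction.} Since there is one static class, there is a loop starting at $\zeta$, of cost less than $\eps_1/2$ and period at least $n_1$, which visits both $D^0$ and $D^1$. Let $w$ be its itinerary, and let $p\ge2$ be the least period of $w^\infty$.

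Let $w'$ be the itinerary of any loop starting at $\zeta$ of cost less than $\eps_1/2$. Step 3 applies to the concatenation of the two loops. The sequences $(ww')^\infty$ and $w^\infty$ are thus $n_1$-periodic, and they share their first $n_1$ letters, so they coincide. Therefore $p$ divides the length of $w'$.

On the other hand, let $h_p$ be the barrier of the covering $(\xi,p)$. The points $\zeta$ and $\varphi(\zeta)$ lie in the same static class for $h_p$, so
\[
h_p(\varphi(\zeta),\zeta)=u(\zeta)-u(\varphi(\zeta))=-A(\zeta,\varphi(\zeta)).
\]
Hence there are loops starting at $\zeta$, of arbitrarily small cost, whose period is congruent to $1$ modulo $p$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{single} and applications}

\begin{proof}[Proof of Theorem \ref{single}]
The first assertion follows from Propositions \ref{several} and \ref{one}, and from Theorem \ref{general}.

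Suppose that a closed non-exact form vanishes on a neighborhood $Y$ of $\A(c)$. We may take for $Y$ a compact submanifold with boundary. The kernel of $H^1(M,\R)\to H^1(Y,\R)$ is a non-zero rational subspace, so it contains a primitive integral class. The reduction of this class modulo $2$ defines a connected double cover which is trivial over $Y$. The preimage of $\A(c)$ in it is disconnected.

Finally, for a single Hamiltonian, $R(c)$ is the intersection, over the weak KAM solutions $u$, of the spaces $R(u,(M,h))$ \cite[Section 5.4]{Man11}. The set $I_0$ of this chain contains $\A(c)$, so $R(c)\subseteq[\A(c)^\bot]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unstable}]
We may assume that the minimum point of $U$ is $0$. For $V=0$, the Aubry set of $(c,0)$ is $\T^m\times\{0\}$, and it is one static class. By Lemma \ref{wandering} and compactness, if $\|V\|_\infty$ is small then the Aubry sets of $H-V$ miss $\{x_1=1/2\}$ for all $c\in C$. By Theorem \ref{single}, for generic such $V$, each $(c,0)$ is interior to its forcing class. The conclusion follows because $C$ is connected.
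\end{proof}

\begin{proof}[Proof of Corollary \ref{escape}]
Write $x=(x_1,x')$, and let $\bar V(x_1,t)$ be the average of $V$ in $x'$. Consider the Lagrangian $\frac12v_1^2+\bar V$ on the circle.

For generic $\bar V$, its minimizing contractible loops of period $1$ all start at one point $s_0$. Indeed, the condition that their starting points form a set of diameter less than $1/n$ is open. It is dense, because one can add a small non-negative potential vanishing only on the graph of one minimizer. Averaging is a continuous open map, so this property also holds for generic $V$. By classical Aubry--Mather theory \cite{Ban88,Mat90}, the $\alpha$-function of this Lagrangian is then minimal on a non-trivial interval, and the Aubry set of a class $c_1$ interior to that interval is $\{s_0\}$.

Fix $\varpi\in\R^{d-1}$ with rationally independent coordinates, and put $c_\lambda=(c_1,\lambda\varpi)$. Up to a constant, the Lagrangian at a class $c$ is $\frac12|v-c|^2+V$. Its time-one minimizers have action and acceleration bounded independently of $c$. Hence
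\begin{equation}\label{speed}
|\dot\gamma-c|\le K ,
\end{equation}
with $K$ independent of $c$. The same holds for $\bar V$, and on the double cover $\R/2\Z\times\T^{d-1}$.

Along the curves satisfying \eqref{speed} with $c=c_\lambda$, the integral $\int_0^1(V-\bar V)$ tends to $0$ uniformly as $\lambda\to\infty$. To see this, approximate $V$ by a trigonometric polynomial and integrate by parts. So the normalized costs of $V$ and of $\bar V$ at $c_\lambda$ differ by $o(1)$.

The normalized costs of $\bar V$ at the classes $(c_1,c')$ depend only on $c'$ modulo $\Z^{d-1}$, so they form a compact family. Each has the single static class $\{s_0\}\times\T^{d-1}$. By Lemma \ref{wandering}, there is $\lambda_0$ such that the Aubry set of $V$ at $c_\lambda$ misses $\{x_1=s_0+1/2\}$ for all $\lambda\ge\lambda_0$. It is therefore disconnected in the double cover $\xi$ above. For generic $V$, Propositions \ref{several} and \ref{one} give $R_\xi(c_\lambda)=\R^d$ for all $\lambda\ge\lambda_0$.

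Apply the proof of Theorem \ref{general} along this half-line, using only the cover $\xi$. We get $\lambda_j\to\infty$ and pseudographs $\G_j$ of class $c_{\lambda_j}$ with $\G_j\vdash_{N_j,\F}\G_{j+1}$. The connecting orbits consist of time-one minimizers for classes within distance $1$ of $c_{\lambda_j}$. By \eqref{speed}, they satisfy $|p-c_{\lambda_j}|\le K+1$.

For each $n$, there is an orbit passing in this way through $\G_0,\dots,\G_n$. Extract a subsequence along which the initial points converge and the duration of each stage is eventually constant. The limit orbit satisfies $|p-c_{\lambda_j}|\le K+1$ during its $j$-th stage, for every $j$. Hence $|p(t)|\to\infty$.
\end{proof}

\end{document}
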